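# A Furstenberg theorem for rational maps, and the connectivity of random Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two rational maps with different measures of maximal entropy cannot share an expanding invariant Cantor set: such a common invariant set is finite or contains an analytic arc. For polynomials it is always finite. We make no assumption on dimension, entropy or periodic points. As an application we extend the Lech–Zdunik theorem on totally disconnected random Julia sets to singular noise, including a coin toss between two maps.

## 1. Introduction

### The problem

Let ν be a compactly supported probability measure on the polynomials of degree at least 2, and let G be the semigroup generated by its support. A sequence ω=(f₁,f₂,…) in the support has a filled Julia set K_ω and a Julia set J_ω=∂K_ω. We choose the f_n independently with law ν. When is J_ω almost surely totally disconnected?

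Lech and Zdunik [LZ], answering a question of Brück, Büger and Reitz [BBR], proved this for z²+c with c uniform in a bounded open set strictly containing {|c|<1/4}. Their method works whenever the set

$$\hat K=\{z\in\mathbb C:\ Gz\text{ is bounded}\}$$

is empty (Proposition 9 below). This set is invariant under all the maps in the support at once. For noise with a density, it is empty or has interior. For discrete noise, it could a priori be an arbitrarily thin Cantor set. The underlying question is therefore one of rigidity: **which compact sets can be invariant under two unrelated maps?**

### Previous results

*Random Julia sets.* Watanabe [W] considered c uniform on a disc whose interior contains a superattracting parameter. He proved that either every J_ω is connected or almost every J_ω is totally disconnected. A cubic analogue of [LZ], assuming fast escape of the critical points, is in [AHS]. Sumi's general theory [Su], which develops [FS], assumes that the kernel Julia set

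$$J_{\ker}=\{z: Gz\subset J(G)\}$$

is empty. Here J(G) is the set where G is not normal. This assumption holds when the support has interior.

*Rigidity.* Furstenberg [Fu] proved that a closed subset of the circle invariant under z² and z³ is finite or the whole circle. See [HS, H3] for later developments in which at least one of the maps is linear. For non-commuting smooth expanding circle maps there are Baire category results of Lamprinakis [La], who notes that very little is known in that case. The rigidity theorems for pairs of rational maps concern Julia sets or measures of maximal entropy [Le, LP, DFG, BH], or infinite sets of common preperiodic points [BD]. To my knowledge, none applies to an arbitrary common invariant Cantor set, which may have dimension zero and contain no periodic point.

### New results

All rational maps have degree at least 2, and μ_f is the measure of maximal entropy of f. A set X is *invariant* under f if f(X)⊂X. The map f is *expanding* on X if some iterate has derivative of norm greater than 1 throughout X. An *analytic arc* is the image of a segment under an injective holomorphic map defined near it.

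**Theorem A.** *Let G be a semigroup of rational maps and X⊂ℂ̂ a compact G-invariant set. Assume that:*

1. *for every x∈X there is h∈G with ‖Dh(x)‖>1;*
2. *there are f,g∈G with μ_f≠μ_g and with no critical points in X.*

*Then X is finite or contains an analytic arc.*

Condition 1 does not depend on the conformal metric, and it allows elements of G to contract on X. It cannot be dropped, since z²+0.01 and z²+0.02 preserve a Cantor set in [0.01,0.03]. The condition μ_f≠μ_g excludes examples such as g=f∘f.

**Corollary.** *Let f and g be finite Blaschke products with μ_f≠μ_g, and let f be expanding on the unit circle. Then every closed subset of the circle invariant under both maps is finite or the whole circle.*

Indeed, Blaschke products have no critical points on the circle, and every arc of the circle is mapped onto it by an iterate of f.

For polynomials the arcs can be excluded.

**Theorem B.** *Let f and g be polynomials with different Julia sets, and let X⊂ℂ be compact and invariant under both. If f is expanding on X and g has no critical point in X, then X is finite.*

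The next two theorems assume no regularity of ν.

**Theorem C.** *Suppose the semigroup G generated by supp ν contains polynomials f,g with different Julia sets.*

1. *Suppose J_ker contains no finite orbit and no critical point of f or g, and that at each of its points |h′|>1 for some h∈G. If K̂=∅, then J_ω is almost surely totally disconnected. If K̂≠∅, then no J_ω is totally disconnected.*
2. *Suppose f is hyperbolic, and that the attracting periodic points of f and the critical points of g in ℂ all have unbounded G-orbits. Then K̂ is finite. If moreover G has no finite orbit in ℂ, then J_ω is almost surely totally disconnected.*

For c₀∈ℂ, let Σ(c₀) be the countable set of numbers y−x² with x and y preperiodic for z²+c₀.

**Theorem D (random Fatou–Julia dichotomy).** *Consider z²+c, where c has a compactly supported law ν. Suppose supp ν contains a parameter c₀ that is postcritically finite or lies outside the Mandelbrot set. Suppose supp ν is not a finite subset of Σ(c₀). Then exactly one of the following holds:*

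- *the G-orbit of 0 is bounded, and every J_ω is connected;*
- *K̂=∅, and J_ω is almost surely totally disconnected.*

This contains the dichotomy of [W] quoted above. It also shows that for any c₀ outside the Mandelbrot set and all but countably many c₁, tossing a coin of any bias between c₀ and c₁ almost surely gives a totally disconnected Julia set.

We do not classify the sets in Theorem A that contain arcs. We also do not decide connectivity for laws that fail the expansion hypotheses or have exceptional finite orbits.

### Method

Suppose X is infinite and contains no analytic arc. We compare two counts of the ways in which G can magnify a tiny piece of X.

- Since μ_f≠μ_g, distinct magnifications with the same coarse data have exponentially separated Taylor polynomials of a fixed degree (§3).
- All the magnified copies lie in X. Growth of sumsets then leaves only subexponentially many possible positions for the image of a typical point (§§4–5).

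Interpolation at a cluster of typical points shows that these two statements are incompatible (§6).

The rescaling limits are in the spirit of Zalcman and of Levin [Le]. The use of sumset growth to restrict self-embeddings comes from Hochman [H1, H2], and we prove the version we need. Lemma 2(c) is modelled on the Morse–Hedlund complexity bound.

## 2. Magnification

In §§2–6 we assume the hypotheses of Theorem A, and suppose that X is infinite and contains no analytic arc. In particular X≠ℂ̂, so after a Möbius conjugation X⊂ℂ.

We write 𝔻(z,r) for an open disc. A *square of depth m* is a half-open dyadic square of side 2^{−m}, and 𝒩_m(A) is the number of such squares meeting A. Logarithms are in base 2.

By compactness, finitely many elements of G suffice in condition 1. Their compositions have arbitrarily large derivative at any given point of X. We replace G by the semigroup generated by these elements together with f and g.

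### Two separated families of measures

Let σ be normalized spherical area and put σ_h=h^*σ/deg h. For each generator write σ_h=σ+dd^cφ_h with φ_h smooth. The formula

$$\varphi_{h\circ a}=\varphi_a+(\varphi_h\circ a)/\deg a$$

gives uniformly bounded potentials φ_h for all h∈G. Hence, for smooth ψ,

$$\Big|\int\psi\,d(\sigma_{h\circ f^n}-\sigma_{f^n})\Big|\le C\|\psi\|_{C^2}\,2^{-n}\qquad(h\in G).$$

Also σ_{f^n}→μ_f [Ly], and the same statements hold for g. Choose ψ that distinguishes μ_f from μ_g, and replace f and g by high iterates. Then the weak closures

$$\mathcal C_0=\overline{\{\sigma_{h\circ f}:h\in G\cup\{\mathrm{id}\}\}},\qquad \mathcal C_1=\overline{\{\sigma_{h\circ g}:h\in G\cup\{\mathrm{id}\}\}}$$

are disjoint. Their elements have bounded potentials, so they have no atoms.

### Admissible words

Since f and g have no critical points in X, for each x∈X we can choose

$$s(x,0)\in G\circ f,\qquad s(x,1)\in G\circ g$$

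with derivatives of modulus greater than 4 at x. By compactness they can all be chosen from a finite set S. Let Λ≥4 bound |s′| on X for all s∈S.

A word w=s_n∘…∘s₁ with s_i∈S and n≥0 is *t-admissible at x∈X* if |s_i′|≥t at the point s_{i−1}∘…∘s₁(x) for every i. Given x∈X and R≥1, there is a word w that is 2-admissible at x and satisfies R/Λ≤|w′(x)|≤R.

**Lemma 1.** *After rescaling the coordinate, the following holds for t∈{2,3,4}. Let w be t-admissible at x and put R=|w′(x)|. Then w is holomorphic on 𝔻(x,10/R), where*

$$|w''|\le R^2/20,\qquad |w'-w'(x)|\le R/2 .$$

*Moreover w is (t−1)-admissible at every point of X in this disc.*

*Proof.* For small ρ, each s∈S with |s′(y)|≥2 at a point y∈X has a contracting inverse branch on 𝔻(s(y),ρ) sending s(y) to y. Composing these gives a univalent inverse branch of w on 𝔻(w(x),ρ).

By Koebe's theorems, w is holomorphic with |w″|≤CR² on 𝔻(x,cρ/R). The intermediate images of this disc stay within ρ of those of x, which gives the last assertion if ρ is small. Now multiply the coordinate by a large constant. ∎

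Let 𝓕 be the closure, under locally uniform spherical convergence on ℂ, of the set of maps

$$\zeta\mapsto w(x+c\zeta),\qquad w\text{ 2-admissible at }x,\quad \tfrac14\le|cw'(x)|\le2 .$$

The family 𝓕 is compact. Indeed, if we remove the last j letters of w, the remaining map is uniformly bounded on |ζ|<2^j by Lemma 1. There are only finitely many words of length at most j.

Each Φ∈𝓕 is meromorphic on ℂ and satisfies Φ(0)∈X and 1/4≤|Φ′(0)|≤2. On |ζ|<5 it is holomorphic with |Φ′−Φ′(0)|≤|Φ′(0)|/2, and hence injective. By approximation we also have:

$$\text{if }u\text{ is 3-admissible at }\Phi(0)\text{ and }\tfrac14\le|c\,(u\circ\Phi)'(0)|\le2,\ \text{ then } u\circ\Phi(c\,\cdot)\in\mathcal F. \tag{1}$$

Lemma 1 and these facts about 𝓕 hold for any finite set S of rational maps preserving a compact subset of ℂ.

Call a set A *K-porous on lines* if, for all z∈ℂ and t∈ℂ∖{0}, one of the discs 𝔻(z+jt,|t|/K) with 0≤j<K misses A. This property passes to subsets and to similar copies.

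**Lemma 2.**

(a) *For all z∈ℂ and i,m≥0, we have 𝒩_{i+m}(X∩𝔻(z,2^{1−i}))≤C𝒩_m(X).*

(b) *X is K-porous on lines for some integer K.*

(c) *For every N≥1 there is an integer V≥2 such that, for infinitely many L, the set X contains N+1 points with mutual distances in [2^{−VL},2^{−L}].*

*Proof.* (a) Choose x∈X in the disc and a 2-admissible word w with 2^i/Λ≤|w′(x)|≤2^i. Apply Lemma 1 and the inclusion w(X)⊂X.

(b) Otherwise, for every K there are z and t for which all K discs meet X. Since K|t| is bounded, r=√K|t| tends to 0. Choose x∈X within |t| of z, and a 2-admissible word w with 1/Λ≤r|w′(x)|≤1. For large K, the map

$$\zeta\mapsto w\Big(x+\frac{t\,\zeta}{|t|\,|w'(x)|}\Big)$$

belongs to 𝓕 and sends [0,1] to within O(K^{−1/2}) of X. A limit of these maps sends [0,1] onto an analytic arc in X, a contradiction.

(c) Being infinite, X contains pairs of distinct points at arbitrarily small distance. Magnifying them, we find for each i≥0 a pair at distance between 2^{−i}/(2Λ) and 2^{1−i}. Counting pairs of squares gives 𝒩_m(X)²≥cm for large m.

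Suppose a square of depth L+1 contains more than 4N squares of depth VL that meet X. Then N+1 of them have the same parity in both coordinates, and these supply the required points.

So if the assertion fails for V, then 𝒩_{VL}(X)≤16N·𝒩_L(X) for all large L. For V>(16N)², iterating this inequality contradicts 𝒩_m(X)²≥cm. ∎

## 3. Distinct magnifications are separated

**Lemma 3.** *There is θ∈(0,1) with the following property. If Φ,Ψ∈𝓕 and |Φ−Ψ|≤3θ on the unit disc, then*

$$h\circ f\circ\Phi\not\equiv\tilde h\circ g\circ\Psi\qquad\text{for all }h,\tilde h\in G\cup\{\mathrm{id}\}.$$

*Proof.* Otherwise there are identities h_n∘f∘Φ_n=h̃_n∘g∘Ψ_n with Φ_n−Ψ_n→0 on the unit disc. By compactness and the identity theorem, we may assume that Φ_n and Ψ_n converge on all of ℂ to the same Φ∈𝓕. Pulling back σ gives

$$\deg(h_n\circ f)\,\Phi_n^*\sigma_{h_n\circ f}=\deg(\tilde h_n\circ g)\,\Psi_n^*\sigma_{\tilde h_n\circ g}.$$

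Divide by the sum of the two degrees and pass to a subsequence. We obtain τ_i∈𝒞_i and α_i≥0 with α₀+α₁=1, such that α₀Φ^*τ₀=α₁Φ^*τ₁ on every disc where Φ is univalent.

By Picard's theorem, the images of these discs cover the sphere except for a countable set. The τ_i have no atoms, so α₀τ₀=α₁τ₁. Comparing masses gives τ₀=τ₁, which contradicts 𝒞₀∩𝒞₁=∅. ∎

Let 𝓕₀={Φ∈𝓕: 1/2≤|Φ′(0)|≤1}. Partition 𝓕₀ into finitely many classes, say M, such that any two maps in one class satisfy |Φ′−Ψ′|≤θ on the closed unit disc. Fix an integer λ with Λ≤2^{λ−1}.

Let k be an integer with 2^{1−k}≤θ, and put D=λk. In each square Q of depth D that meets X, choose a point x_Q∈X. Note that diam Q≤θΛ^{−k}.

For b∈{0,1}^k, define a word u_{Q,b} of length k as follows. Start at x_Q, and at step i apply s(x,b_i), where x is the current point. This word is 4-admissible at x_Q, and hence 3-admissible at every point of X∩Q̄.

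A *path of length n from a∈X* is a sequence of n blocks b¹,…,bⁿ∈{0,1}^k. Starting from w₀=id, it determines

$$Q_j=\text{the square of depth }D\text{ containing }w_j(a),\qquad w_{j+1}=u_{Q_j,b^{j+1}}\circ w_j,$$

$$\ell_j=\lceil\log|w_j'(a)|\rceil,\qquad \Phi_j(\zeta)=w_j(a+2^{-\ell_j}\zeta)\in\mathcal F_0 .$$

Each w_j is 3-admissible at a, and

$$\ell_0=0,\qquad k\le\ell_{j+1}-\ell_j\le D. \tag{2}$$

The *record* of the path is the sequence (ℓ_j, Q_j, class of Φ_j) for 0≤j≤n. For a germ F at 0, put ‖F‖_N=max_{0≤i≤N}|F^{(i)}(0)|/i!.

**Proposition 4.** *There are N≥1 and c∈(0,1), depending on k, with the following property. If two distinct paths of length n from the same point have the same record, then their final maps satisfy*

$$\|\Phi_n-\Psi_n\|_N\ge c^n .$$

*Proof.* For each Q, consider the compact set of pairs Φ,Ψ∈𝓕₀ with Φ(0),Ψ(0)∈Q̄ and |Φ′−Ψ′|≤θ on the closed unit disc.

*Different blocks.* Let b≠b′, and let u be the word determined by the bits preceding their first difference. Exchanging roles if necessary, we have

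$$u_{Q,b}=h\circ f\circ u,\qquad u_{Q,b'}=\tilde h\circ g\circ u .$$

Put R=|u′(x_Q)|, so that 1≤R≤Λ^k. For |ζ|≤1, the points Φ(ζ/R) and Ψ(ζ/R) lie in 𝔻(x_Q,3/R) and differ by at most 2θ/R. By Lemma 1 and (1), the maps u∘Φ(·/R) and u∘Ψ(·/R) belong to 𝓕 and differ by at most 3θ on the unit disc. Lemma 3 gives

$$u_{Q,b}\circ\Phi-u_{Q,b'}\circ\Psi\not\equiv0 .$$

As Q, b, b′, Φ and Ψ vary, these differences form a compact family of nonzero holomorphic functions on |ζ|<Λ^{−k}. Hence there are N≥1 and c₁>0 such that each has ‖·‖_N≥c₁.

*Equal blocks.* Let u=u_{Q,b}. On |ζ|<Λ^{−k} we have u∘Φ−u∘Ψ=(Φ−Ψ)H, where

$$H=\int_0^1u'\big(\Psi+t(\Phi-\Psi)\big)\,dt .$$

Lemma 1 gives |H−u′(x_Q)|≤|u′(x_Q)|/2, so |1/H|≤2. By Cauchy's estimates,

$$\|u\circ\Phi-u\circ\Psi\|_N\ge c_2\|\Phi-\Psi\|_N$$

for some c₂>0 depending only on k and N.

*Conclusion.* The two paths use the same square and the same rescaling at each step. By (2), this rescaling multiplies ‖·‖_N by at least 2^{−DN}. Put d_j=‖Φ_j−Ψ_j‖_N and c=2^{−DN}min(c₁,c₂,1). Then d_{j+1}≥c when the blocks differ, and d_{j+1}≥cd_j when they agree. They differ at least once, so d_n≥cⁿ. ∎

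## 4. Growth of sumsets

**Lemma 5.** *Given K and ε∈(0,1), there are κ,c>0 with the following property. Let A be bounded and K-porous on lines. Let B lie in a square of depth i and satisfy 𝒩_{i+m}(B)≥2^{εm/2}. Then*

$$\mathcal N_{i+m}(A+B)\ge c\,2^{2\kappa m}\,\mathcal N_{i+m}(A).$$

*Proof.* Rescale so that 2^{−i−m}=1, and write |·| for area. Put

$$\tau=\varepsilon/4,\qquad \eta=2^{-1/\tau},\qquad \rho=\max(2K,1/\eta),\qquad \xi=\eta/(128K^2).$$

Choose C₁ so that every set of diameter d splits into at most C₁ sets of diameter at most ξd. Define α>0 by (2C₁)^α=1+1/(2K).

*Claim.* Let E be a Borel subset of the 1-neighbourhood of A. Let F be a nonempty finite ρ-separated set, and put d=max(1,diam F). Then

$$|E+F|\ge(\#F\cdot d^{-\tau})^\alpha\,|E|. \tag{3}$$

We use induction on #F. The case #F=1 is trivial, so assume #F≥2, which gives d≥ρ. Choose F₀⊂F of diameter at most ξd with #F₀≥#F/C₁. Fix b₀∈F₀, and let F′ consist of the points of F within ηd/2 of b₀.

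Suppose first that #F′≥#F/2. Then F′ is a proper subset of F, and max(1,diam F′)≤ηd. Since η^τ=1/2, inequality (3) for F′ implies (3) for F.

Otherwise choose F₁⊂F∖F′ of diameter at most ξd with #F₁≥#F/(2C₁). Fix b₁∈F₁ and put t=b₁−b₀, so that |t|≥max(2K,ηd/2).

Tile the plane by the square cells of a translate of the lattice (t/4K)ℤ[i]. Let E′ consist of the points of E at distance greater than ξd from the edges of the cells. Averaging over translates, we can arrange that

$$|E'|\ge\Big(1-\frac{16K\xi d}{|t|}\Big)|E|\ge\Big(1-\frac1{4K}\Big)|E|.$$

For a cell Q put a_Q=|E′∩Q|. By porosity and |t|≥2K, one of any K consecutive cells Q,Q+t,…,Q+(K−1)t misses E. So along each such progression, the nonzero a_Q come in runs of length less than K. Each run contributes at least its sum plus its maximum to Σ_Q max(a_Q,a_{Q−t}). Therefore

$$\sum_Q\max(a_Q,a_{Q-t})\ge\Big(1+\frac1K\Big)|E'|\ge\Big(1+\frac1{2K}\Big)|E|.$$

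The sets (E′∩Q)+F₀ and (E′∩(Q−t))+F₁ both lie in (E+F)∩(Q+b₀). Apply the induction hypothesis to each of them and sum over Q:

$$|E+F|\ge\Big(\frac{\#F\cdot d^{-\tau}}{2C_1}\Big)^{\alpha}\sum_Q\max(a_Q,a_{Q-t}).$$

By the choice of α, this proves (3).

Finally, take E to be the whole 1-neighbourhood of A, and F a maximal ρ-separated subset of B. Then #F≥c2^{εm/2} and d≤2^{m+1}. The lemma follows with κ=αε/8. ∎

## 5. Most points have few magnified images

Put

$$\delta=\limsup_{m\to\infty}\frac{\log\mathcal N_m(X)}m,$$

$$P(a,\ell)=\{w(a):\ w\text{ is 2-admissible at }a,\ \tfrac14\le2^{-\ell}|w'(a)|\le2\}\subset X .$$

An interval of integers [ℓ,ℓ+D) is *ε-rich for a* if 𝒩_D(P(a,ℓ))≥2^{εD}. In this section D is an arbitrary positive integer.

**Proposition 6.** *For each ε∈(0,1) there are D₀(ε), β>0 and C with the following property. Let Z(ε,T) be the set of a∈X such that, for some D≥D₀(ε), the ε-rich intervals of length D contained in [0,T) cover at least εT integers. Then*

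$$\mathcal N_T(Z(\varepsilon,T))\le C\,2^{(\delta-\beta)T}.$$

*Proof.* Take κ from Lemma 5, with K given by Lemma 2(b). Let m be large, depending on ε. Call a square Q of depth i *thin* if

$$\mathcal N_{i+m}(X\cap Q)\le2^{(\delta-\kappa)m}.$$

*Step 1. Suppose D is large in terms of m, and [ℓ,ℓ+D) is ε-rich for a. Then at least εD/5 of the squares containing a with depth in [ℓ,ℓ+D) are thin.*

Constants in this step do not depend on m. Sort the words defining P(a,ℓ) into at most C4^m groups, in each of which 2^{−ℓ}w′(a) varies by at most 2^{−m}. One group gives a set P′⊂P(a,ℓ) with

$$\mathcal N_D(P')\ge2^{\varepsilon D}/(C4^m).$$

Let v be one of the values of 2^{−ℓ}w′(a) in this group.

Let χ_i be the maximum of 𝒩_{i+m}(P′∩Q) over squares Q of depth i, so that 1≤χ_i≤4^m. For each residue r modulo m,

$$\mathcal N_D(P')\le C4^m\prod_{0\le i<D,\ i\equiv r}\chi_i .$$

Taking logarithms and summing over r gives Σ_{i<D} log χ_i≥εmD−Cm². Hence χ_i≥2^{εm/2} for at least εD/4−Cm indices i. For large D, at least εD/5 of these satisfy i≥m.

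Fix such an i. Let B be the part of P′ in a square realizing χ_i. Let A be the part of X in the square of depth ℓ+i containing a. For z∈A and w in our group, Lemma 1 gives

$$w(z)=w(a)+2^\ell v\,(z-a)+O(2^{-i-m}+2^{-2i}).$$

Since i≥m and w(z)∈X, the set B+2^ℓv(A−a) lies within O(2^{−i−m}) of X. Its diameter is O(2^{−i}). By Lemma 2(a), it meets at most C𝒩_m(X) squares of depth i+m. Lemma 5 now yields

$$\mathcal N_{\ell+i+m}(A)\le C\,2^{-2\kappa m}\mathcal N_m(X)\le2^{(\delta-\kappa)m},$$

provided m is large. This proves Step 1.

*Step 2. Counting.* Put η=ε²/10 and let a∈Z(ε,T). Selecting greedily from the left gives disjoint rich intervals of total length at least εT/2. By Step 1, the point a lies in at least ηT thin squares of depth less than T. At least ηT/m of these depths lie in one residue class modulo m.

We may take m≥3/(κη). By Lemma 2(a), we may also assume that every square has at most 2^{(δ+κη/3)m} subsquares m levels deeper that meet X.

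Specify the residue class and the set of thin levels in it, and then count squares m levels at a time. This gives

$$\mathcal N_T(Z(\varepsilon,T))\le C_m\,2^{T/m}\,2^{(\delta+\kappa\eta/3)T}\,2^{-\kappa\eta T}\le C_m\,2^{(\delta-\kappa\eta/3)T}.\qquad∎$$

## 6. Proof of Theorem A

**Constants.** Put ε=1/(4λ(1+3λ)). Choose k so large that, with D=λk,

$$2^{1-k}\le\theta,\qquad D\ge D_0(\varepsilon),\qquad \mathcal N_D(X)\le8^D,\qquad MD\le2^{k/4}.$$

Take N and c from Proposition 4, and then V from Lemma 2(c). Choose an integer p>D with 2^{D−p}≤c/2, and put

$$q=VN+2,\qquad \varepsilon'=\frac1{4pq(N+1)} .$$

For a large integer L, put

$$n=\lfloor L/p\rfloor,\qquad T_1=(n+1)D,\qquad T=(q+1)L,\qquad Z=Z(\varepsilon,T_1)\cup Z(\varepsilon',T).$$

**Step 1. For arbitrarily large L there are a₀,…,a_N∈X∖Z with mutual distances in [2^{−VL},2^{−L}].**

If δ=0, then Z is empty for large L by Proposition 6, and Lemma 2(c) applies.

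Suppose δ>0. The ratio T₁/T tends to a constant in (0,1). So Proposition 6 and Lemma 2(a) give 𝒩_T(Z)≤2^{(δ−β′)T} for some β′>0 and all large L.

Since 𝒩_m≤𝒩_{m+1}≤4𝒩_m, there is a sequence of L along which 𝒩_T(X)=2^{δT+o(L)}. Along it, the same estimate holds for X∖Z. Lemma 2(a) then gives

$$\mathcal N_{2L}(X\setminus Z)\ge\frac{\mathcal N_T(X\setminus Z)}{C\,\mathcal N_{T-2L}(X)}\ge2^{2\delta L-o(L)}.$$

On the other hand, 𝒩_{L+1}(X)≤2^{δL+o(L)}. Hence some square of depth L+1 contains more than 4N squares of depth 2L that meet X∖Z. As in Lemma 2(c), these supply the required points.

**Step 2. Many paths from a₀ have the same record.**

There are 2^{kn} paths of length n from a₀. For any one of them, (2) shows that the intervals [ℓ_j,ℓ_j+D) lie in [0,T₁) and that the intervals [ℓ_j,ℓ_j+k) are disjoint. Since a₀∉Z(ε,T₁), at most εT₁/k=ελ(n+1) of the intervals [ℓ_j,ℓ_j+D) are ε-rich for a₀.

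There are at most Dⁿ possible sequences (ℓ_j). Given this sequence, Q_j must meet P(a₀,ℓ_j). So there are at most 8^D choices for Q_j at a rich index, and at most 2^{εD} at any other index. The number of records is therefore at most

$$\big(MD\cdot2^{\varepsilon D}\cdot8^{\varepsilon\lambda D}\big)^{n+1}\le2^{k(n+1)/2}.$$

Thus at least 2^{k(n−1)/2} paths share one record. Let ℓ be their common value of ℓ_n, so that ℓ≤Dn≤L.

**Step 3. These paths are distinguished by the images of a₀,…,a_N.**

Take two of these paths, with final words w and w̃, and put Δ=Φ_n−Ψ_n. The function Δ is holomorphic and bounded on |ζ|≤2, with a bound independent of L. By Proposition 4, there is r≤N with |Δ^{(r)}(0)|/r!≥cⁿ.

The points ζ_i=2^ℓ(a_i−a₀) satisfy

$$|\zeta_i|\le2^{(D-p)n}\le(c/2)^n,\qquad |\zeta_i-\zeta_j|\ge2^{-VL}\quad(i\ne j).$$

By the residue theorem,

$$\sum_{i=0}^r\frac{\Delta(\zeta_i)}{\prod_{j\le r,\,j\ne i}(\zeta_i-\zeta_j)}
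=\frac1{2\pi\mathrm i}\oint_{|\zeta|=1}\frac{\Delta(\zeta)\,d\zeta}{\prod_{j\le r}(\zeta-\zeta_j)}
=\frac{\Delta^{(r)}(0)}{r!}+O\big((c/2)^n\big).$$

Now Δ(ζ_i)=w(a_i)−w̃(a_i), and cⁿ≥2^{−pn}≥2^{−L}. So for large L,

$$\max_i|w(a_i)-\tilde w(a_i)|\ge\frac{c^n\,2^{-VNL}}{2N+2}>2^{1-qL}.$$

Hence distinct paths in our family give distinct (N+1)-tuples of squares of depth qL.

**Step 4. Contradiction.**

Each final word w is 3-admissible at a₀, and 1/2≤2^{−ℓ}|w′(a₀)|≤1. By Lemma 1, w(a_i)∈P(a_i,ℓ) for every i. Steps 2 and 3 give, for large L,

$$\prod_{i=0}^N\mathcal N_{qL}(P(a_i,\ell))\ge2^{k(n-1)/2}\ge2^{L/(4p)}.$$

So the interval [ℓ,ℓ+qL) is ε′-rich for some a_i. It lies in [0,T), and its length is at least ε′T and at least D₀(ε′). Thus a_i∈Z(ε′,T), contrary to Step 1. This proves Theorem A. ∎

## 7. Proof of Theorem B

**Lemma 7.** *Let a polynomial f be expanding on a compact invariant set Y⊂ℂ with connected complement. Then Y is totally disconnected.*

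*Proof.* Passing to an iterate, we may assume |f′|≥3 on Y. Since Y⊂J(f), it has empty interior. So every subcontinuum of Y has empty interior and connected complement, and such plane continua are tree-like [Bi]. By Heath's theorem [He], a locally injective map from a continuum onto a tree-like continuum is a homeomorphism. Hence f is injective on each component of Y.

The pairs (x,y) lying in a common component of Y form a compact set. On this set the polynomial (f(x)−f(y))/(x−y) does not vanish, and on the diagonal it has modulus at least 3. So there is r>0 such that, for these pairs,

$$|f(x)-f(y)|\le r\ \Longrightarrow\ |x-y|\le\tfrac12|f(x)-f(y)|.$$

Cover Y by finitely many sets of diameter at most r, say p of them. Their preimages under fⁿ cover any component of Y by p sets of diameter at most 2^{−n}r. Each component is therefore finite, and so is a point. ∎

**Lemma 8.** *Let a polynomial f be expanding on a compact invariant set X⊂ℂ that contains an analytic arc. Then X=J(f), and this set is a round circle.*

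*Proof.* Assume |f′|≥4 on X, and use Lemma 1 and the family 𝓕 with S={f}. Let γ:[−2,2]→X be an analytic arc. Let Y be the set of subsequential limits of the sequences fⁿ(γ(t_n)) with |t_n|≤1. It is compact and invariant.

For such a sequence put c_n=γ′(t_n)/|(fⁿ∘γ)′(t_n)|. The maps fⁿ(γ(t_n)+c_nζ) subconverge to some Φ∈𝓕 with Φ([−1,1])⊂X. So an analytic arc of X passes through every point of Y. Taking t_n=0 shows that Y itself contains an arc.

By Lemma 7, ℂ∖Y has a bounded component U. By the maximum principle, U is a Fatou component. By Sullivan's theorem we may replace U by an iterated image and assume it is periodic, still with ∂U⊂Y.

Expansion near ∂U rules out parabolic basins and Siegel discs, so U is an immediate attracting basin. The standard pullback argument for expanding boundaries shows that ∂U is locally connected. By the maximum principle it is a Jordan curve. The return map on ∂U is conjugate to an expanding Blaschke product on the circle.

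Choose x∈∂U on the boundary of a round disc contained in U. An analytic arc of X passes through x and misses U. Since U is a Jordan domain, near x it lies on one side of this arc. So there is also a round disc outside U with x on its boundary.

The two discs are tangent at x, with unit tangent vector v. Hence x+tv lies within O(t²) of ∂U for small real t. Take a limit Φ∈𝓕 of the maps fⁿ(x+vζ/|(fⁿ)′(x)|), with n running through multiples of the period. Then Φ([−1,1])⊂∂U.

The iterates of this arc under the return map cover ∂U, and there are no critical points on the orbit of ∂U. So ∂U is an analytic Jordan curve. By a classical theorem of Fatou (see [Br, Lemma 9.1]), an analytic Jordan curve bounding an immediate attracting basin of a rational map is a circle.

A polynomial preserving the unit circle has the form az^d with |a|=1. Hence J(f)=∂U⊂X⊂J(f). ∎

*Proof of Theorem B.* The measures μ_f and μ_g have different supports, so Theorem A applies to the semigroup generated by f and g. If X were infinite, it would contain an analytic arc. By Lemma 8, X=J(f) would be a circle. Since g preserves this circle, we would have J(g)=J(f), a contradiction. ∎

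## 8. Random Julia sets

Choose R such that |h(z)|≥2|z| whenever |z|≥R and h∈supp ν. Let d bound the degrees in supp ν. The set K̂ is compact, G-invariant, and contained in every K_ω.

The following is the argument of [LZ], written for arbitrary degree.

**Proposition 9.** *If K̂=∅, then J_ω is almost surely totally disconnected.*

*Proof.* Put W=𝔻(0,2R) and F_n=f_n∘…∘f₁. Each point of W̄ is sent outside W̄ by some composition of maps in supp ν. This persists when the point and the maps are perturbed. By compactness there are n₀ and p>0 such that every point leaves W within n₀ steps with probability at least p. Hence

$$\mathbb P(F_n(z)\in W)\le Ce^{-\gamma n}\qquad(z\in\mathbb C)$$

for some γ>0.

Let I_n be the number of indices i≤n for which f_n∘…∘f_{i+1} sends a critical value of f_i into W. By independence, 𝔼I_n is bounded in n. By Fatou's lemma, almost surely there is an integer I such that I_n≤I for infinitely many n.

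Fix such an ω and a point z∈K_ω. Let U_n be the component of F_n^{−1}(W) containing z. These are nested topological discs, and F_n(U_{n+1})⊂𝔻(0,R).

If I_n≤I, then F_n:U_n→W has degree at most d^I. Divide {R<|z|<2R} into d^I round annuli of equal modulus. One of them contains no critical value of this map. It lifts to an annulus in U_n that surrounds U_{n+1} and has modulus at least cd^{−2I}.

By Grötzsch's inequality, ⋂U_n={z}. So the component of K_ω containing z is a point. ∎

*Proof of Theorem C.* (1) The case K̂=∅ is Proposition 9. Suppose K̂≠∅. We show that K̂ contains an arc, which is clear if it has interior.

If K̂ has empty interior, then each of its points is a limit of points with unbounded orbit. So K̂⊂J(G), and by invariance K̂⊂J_ker. By hypothesis K̂ is then infinite, and Theorem A provides an arc.

This arc lies in every K_ω. If J_ω were totally disconnected, it would not separate the plane. Then K_ω would equal J_ω and could not contain an arc.

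(2) We have K̂⊂K(f). If K̂ met the interior of K(f), then, being closed and invariant, it would contain an attracting cycle of f. So K̂⊂J(f), where f is expanding. Also K̂ contains no critical point of g. By Theorem B, K̂ is finite. If G has no finite orbit in ℂ, then K̂ is empty and Proposition 9 applies. ∎

*Proof of Theorem D.* If 0∈K̂, then all critical orbits are bounded, and every J_ω is connected by [BBR, Theorem 1.1].

Suppose 0∉K̂, and put f=z²+c₀. Every bounded Fatou component of f lies in the basin of a cycle through 0. Hence K̂⊂J(f).

Mañé's theorem [Ma, ST] states that a rational map is expanding on a compact invariant subset of its Julia set, provided that this subset contains no critical or parabolic point and misses the ω-limit set of every recurrent critical point. So f is expanding on K̂.

Since c₀∈Σ(c₀), the support contains some c₁≠c₀. The map g=z²+c₁ has no critical point in K̂. Its Julia set differs from that of f, because a common Julia set would be invariant under translation by c₁−c₀. By Theorem B, K̂ is finite, so its points are preperiodic for f.

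If K̂ contained a point x, then supp ν would lie in K̂−x², a finite subset of Σ(c₀). This is excluded by hypothesis. Hence K̂=∅, and Proposition 9 completes the proof. ∎

## References

- [AHS] A. M. Alves, G. Honorato, M. Salarinoghabi, *Random dynamics of a family of cubic polynomials*, arXiv:2603.10209.
- [BBR] R. Brück, M. Büger, S. Reitz, *Random iterations of polynomials of the form z²+c_n: connectedness of Julia sets*, Ergodic Theory Dynam. Systems 19 (1999).
- [BD] M. Baker, L. DeMarco, *Preperiodic points and unlikely intersections*, Duke Math. J. 159 (2011).
- [BH] F. Bianchi, Y. M. He, *Joining rigidity for rational maps*, arXiv:2609.14890.
- [Bi] R. H. Bing, *Snake-like continua*, Duke Math. J. 18 (1951).
- [Br] H. Brolin, *Invariant sets under iteration of rational functions*, Ark. Mat. 6 (1965).
- [DFG] R. Dujardin, C. Favre, T. Gauthier, *When do two rational functions have locally biholomorphic Julia sets?*, Trans. Amer. Math. Soc. 376 (2023).
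- [FS] J. E. Fornæss, N. Sibony, *Random iterations of rational functions*, Ergodic Theory Dynam. Systems 11 (1991).
- [Fu] H. Furstenberg, *Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation*, Math. Systems Theory 1 (1967).
- [H1] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy in ℝ^d*, arXiv:1503.09043.
- [H2] M. Hochman, *Some problems on the boundary of fractal geometry and additive combinatorics*, arXiv:1608.02711.
- [H3] M. Hochman, *Dense times-b orbits from times-a invariant sets and measures, in zero entropy*, arXiv:2609.21481.
- [He] J. W. Heath, *Each locally one-to-one map from a continuum onto a tree-like continuum is a homeomorphism*, Proc. Amer. Math. Soc. 124 (1996).
- [HS] M. Hochman, P. Shmerkin, *Equidistribution from fractal measures*, Invent. Math. 202 (2015).
- [La] G. Lamprinakis, *Joint invariant sets for non-commutative expanding Markov maps of the circle*, arXiv:2111.02261.
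- [Le] G. Levin, *Symmetries on Julia sets*, Math. Notes 48 (1990).
- [LP] G. Levin, F. Przytycki, *When do two rational functions have the same Julia set?*, Proc. Amer. Math. Soc. 125 (1997).
- [Ly] M. Lyubich, *Entropy properties of rational endomorphisms of the Riemann sphere*, Ergodic Theory Dynam. Systems 3 (1983).
- [LZ] K. Lech, A. Zdunik, *Total disconnectedness of Julia sets of random quadratic polynomials*, arXiv:2004.06955.
- [Ma] R. Mañé, *On a theorem of Fatou*, Bol. Soc. Brasil. Mat. 24 (1993).
- [ST] M. Shishikura, Tan Lei, *An alternative proof of Mañé's theorem on non-expanding Julia sets*, in *The Mandelbrot Set, Theme and Variations*, Cambridge Univ. Press, 2000.
- [Su] H. Sumi, *Random complex dynamics and semigroups of holomorphic maps*, arXiv:0812.4483.
- [W] T. Watanabe, *On the stochastic bifurcations regarding random iterations of polynomials of the form z²+c_n*, arXiv:2206.06702.
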